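\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\g}{\mathfrak{g}}

\title{A logarithmic diameter theorem\\ in compact simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the words of length $C\log\frac1\delta$ in any finite symmetric set generating a dense subgroup of a compact simple Lie group $G$ are $\delta$-dense, for a set of scales $\delta$ of positive lower density with respect to $\log\log\frac1\delta$. No arithmetic or genericity assumption is made on the generators, and $C$ depends only on $G$.
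\end{abstract}

\section{Introduction}

This paper is about the speed at which an arbitrary dense subgroup fills a compact connected simple Lie group $G$.

Let $S$ be a finite symmetric subset of $G$ containing $1$. For $\delta>0$, write $\diam_\delta(S)$ for the least integer $n$ such that every point of $G$ is within distance $\delta$ of the product set $S^n$. Comparing volumes shows that $\diam_\delta(S)$ is at least a constant multiple of $\log\frac1\delta/\log|S|$. The spectral gap conjecture predicts that $\log\frac1\delta$ is the true order of magnitude whenever $S$ generates a dense subgroup. Our result is that, for every such $S$, this prediction is correct at a positive proportion of the scales.

\begin{theorem}[Diameter Theorem]\label{main}
Let $G$ be a compact connected simple Lie group. There are constants $C,c>0$, depending only on $G$, with the following property.\\
If $S\ni 1$ is a finite symmetric set generating a dense subgroup of $G$, then the set
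$$\mathcal{M}=\{m\geq 1 \,|\, \diam_{2^{-m}}(S)\leq Cm\}$$
satisfies
$$\liminf_{N\to\infty}\ \frac{1}{\log N}\int_{\mathcal{M}\cap[1,N]}\frac{dm}{m}\geq c.$$
In particular,
$$\liminf_{\delta\to0}\ \frac{\diam_\delta(S)}{\log_2\frac1\delta}\leq C.$$
\end{theorem}

For arbitrary generators, the Solovay--Kitaev Theorem \cite{kitaev,dn} gives $\diam_\delta(S)=O((\log\frac1\delta)^\alpha)$ for some $\alpha$, and Varj\'u \cite{varju} proved a corresponding statement for random walks. Kuperberg \cite{kuperberg} showed that any $\alpha>1.4405$ is admissible, and Yehuda \cite{yehuda} lowered this to $1.1375$ for $SU(2)$. As far as we know, the exponent $1$ was not available for arbitrary $S$ along any sequence of scales.

A spectral gap implies the logarithmic bound at all scales \cite{hrc}. Such a gap is known when the generators have algebraic entries, by work of Bourgain and Gamburd \cite{bgsu2,bgsud} for $SU(n)$ and of Benoist and de Saxc\'e \cite{bds} in general; the latter rests on the Product Theorem of de Saxc\'e \cite{saxce}. The constants in those proofs depend on the heights of the entries, so the uniformity in Theorem~\ref{main} appears to be new even in that case. We stress that we do not prove the spectral gap conjecture, nor the logarithmic bound at every scale, and that our proof gives no efficient algorithm.

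\bigskip

Algebraicity serves to ensure that distinct words of length $n$ are at distance at least $2^{-O(n)}$. We do not try to prove such a separation. Instead we take advantage of its failure. Suppose that a word of length $n$ is at distance $2^{-Kn}$ from the identity, with $K$ large. At scales between $2^{-n}$ and $2^{-Kn}$, this may slow down the growth of $S^n$. But iterated commutators of that word give abnormally short words at finer scales, down to about $2^{-K^3n}$. We use them to move copies of a separated set to different scales, and to pack the copies into a set of positive dimension, losing only a constant factor in word length. The Product Theorem then applies, on a range of scales long enough to make up for the earlier delay.

Conjugating a small element in order to shift scales is the basic device of \cite{kuperberg}, and the commutators we use are those of Elkasapy \cite{elkasapy}, which build on \cite{et}. Drawing information from superexponentially close pairs is reminiscent of work on Bernoulli convolutions, such as \cite{bv}. Besides the Product Theorem, we rely on Breuillard's strong Tits alternative \cite{breuillard}, on the metric Ramsey theorem \cite{blmn,mn}, and, for an a priori bound, on \cite{kuperberg}.

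\paragraph{}

Section~\ref{tools} constructs small elements and gives three ways of enlarging a separated set. These are assembled in Section~\ref{proof}, where Theorem~\ref{main} is proved.

\paragraph{}

Throughout, $G$ has dimension $d$ and simple Lie algebra $\g$, and $\Gamma$ is the dense subgroup generated by $S$. We fix an invariant Euclidean norm on $\g$ and the associated bi-invariant distance on $G$, and put $\|g\|=d(g,1)$. Rescaling, we may assume that $\exp$ is $2$-bi-Lipschitz from $B(0,4)$ onto $B(1,4)$, and that $\Ad$ is bi-Lipschitz on $B(1,4)$. The following conventions are in force.
\begin{itemize}
\item[-] The word length of $\gamma\in\Gamma$ is $\ell(\gamma)$, and $S^t=\{\gamma\,|\,\ell(\gamma)\leq t\}$ for real $t$. We abbreviate $T(m)=\diam_{2^{-m}}(S)$. The covering number of a set $A$ by balls of radius $\delta$ is $N(A,\delta)$.
\item[-] The constants $C$, $c$ and those implied by $O(\cdot)$, $\ll$ and $\simeq$ never depend on $S$. They depend only on $G$, and on the parameters $a$, $\kappa$, $B$ in the statements where these occur.
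\item[-] When one of the variables $x,y,n,h,w,m,M,N$ is said to be \emph{large}, the threshold may depend on $S$. Thresholds for $k$, $K$ and $\Lambda$ do not.
\end{itemize}

\section{Small elements and separated sets}\label{tools}

\subsection{Words close to the identity}

For $x\geq0$, let
$$s(x)=\min\{\ell(\gamma)\,|\, 2^{-x-1}\leq\|\gamma\|\leq 2^{-x}\}
\quad\mbox{and}\quad \sigma(x)=\max_{0\leq y\leq x}s(y).$$
We think of $s(x)$ as the cost of an element of \emph{depth} $x$. It tends to infinity with $x$, and $\sigma(x)\leq T(x+2)$. By \cite[Theorem~1.2]{kuperberg}, one has $T(m)=O_S(m^{\alpha})$ for every $\alpha>1.4405$, so that
\begin{equation}\label{apriori}
T(m)\leq m^{3/2}\quad\mbox{for $m$ large.}
\end{equation}

The direction of a small element can be prescribed at the price of a constant factor. It will matter that this factor is independent of the precision.

\begin{lemma}\label{steer}
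Let $a\geq1$ and $\eta>0$, and let $x$ be large in terms of $S$, $a$ and $\eta$. For every $Y\in\g$ with $|Y|\leq a2^{-x}$, there is $\gamma\in\Gamma$ such that
$$|\log\gamma-Y|\leq\eta2^{-x}\quad\mbox{and}\quad \ell(\gamma)\leq C(G,a)\,s(x).$$
In particular, $s(x')\ll s(x)$ if $x$ is large and $|x-x'|\ll1$.
\end{lemma}
\begin{proof}
Let $X$ be a unit vector. As $\g$ is simple, the subspaces $[\g,(\Ad g)X]$, $g\in G$, span $\g$. Hence the map $(g_i)\mapsto\sum_{i=1}^d(\Ad g_i)X$ is a submersion at some point, and the differences of two of its values fill a ball $B(0,r)$. The same $r$ works for all nearby $X$, so by compactness it can be chosen independently of $X$.

Now let $\gamma_0$ realize $s(x)$. By the above, $Y=\sum_{i\leq p}\pm(\Ad g_i)\log\gamma_0$ for some $g_i\in G$ and some $p$ bounded in terms of $G$ and $a$. Choose $\gamma_i\in\Gamma$ close enough to $g_i$; their lengths are bounded by some $\ell_0(S,a,\eta)$. The element $\gamma=\prod\gamma_i\gamma_0^{\pm1}\gamma_i^{-1}$ satisfies
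$$|\log\gamma-Y|\leq\tfrac\eta2\,2^{-x}+O(4^{-x}),$$
and $\ell(\gamma)\leq p(s(x)+2\ell_0)\leq 2p\,s(x)$ for $x$ large.
\end{proof}

\begin{lemma}\label{arith}
For $x$ large,
\begin{enumerate}
\item $s(x+y)\ll s(x)+s(y)$ whenever $0\leq y\leq x$,
\item $s(qx)\ll q^{3/2}s(x)$ for every integer $q\geq1$,
\item $\sigma(kx)\ll k^{3/2}\sigma(x)$ for every real $k\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $e_1,e_2,e_3$ spanning a copy of $\mathfrak{su}(2)$ in $\g$, with $[e_1,e_2]=e_3$ and cyclically. These vectors have a common norm $\lambda$. We write $[g,h]=ghg^{-1}h^{-1}$ and use the formula
$$\log[e^X,e^Y]=[X,Y]+O\big(|X||Y|(|X|+|Y|)\big).$$

1. If $y$ is bounded in terms of $G$, apply Lemma~\ref{steer}. Otherwise, take $\gamma$ and $\gamma'$ whose logarithms approximate $\frac{3}{4\lambda}2^{-x}e_1$ and $2^{-y}e_2$ with a small fixed relative error. Then $\|[\gamma,\gamma']\|$ lies in $[2^{-x-y-1},2^{-x-y}]$. By Lemma~\ref{steer}, we can have $\ell(\gamma)\ll s(x)$, and also $\ell(\gamma')\ll s(y)$ if $y$ is large. For the remaining $y$, the density of $\Gamma$ gives $\ell(\gamma')=O_S(1)\leq s(x)$.

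2. Following \cite{elkasapy}, define words in two letters $f_0,f_1$ by $f_{j+2}=[f_{j+1},f_j^{-1}]$. The words $g_j=f_j^{-1}f_{j+1}$ satisfy $f_{j+1}=f_jg_j$ and $g_{j+1}=f_j^{-1}g_j^{-1}$, so $f_j$ and $g_j$ have length at most $2^{j+1}$. Let $F_0=F_1=1$ and $F_{j+2}=F_j+F_{j+1}$. For bounded $X$ and $Y$,
$$\log f_j(e^{tX},e^{tY})=t^{F_j}L_j(X,Y)+O_j(t^{F_j+1}),$$
where $L_0=X$, $L_1=Y$ and $L_{j+2}=[L_j,L_{j+1}]$. Each $L_j(e_1,e_2)$ is one of the $e_i$. Apply this with $t=2^{-x}$ and $(X,Y)$ very close to $(\frac3{4\lambda})^{1/F_j}(e_1,e_2)$. By Lemma~\ref{steer}, for $x$ large in terms of $j$,
$$s(F_jx)\leq C_12^js(x),$$
where $C_1$ does not depend on $j$. Let $C_2$ be the constant of the first item. Since $(\frac{1+\sqrt5}2)^{3/2}>2$, we may fix $j$ such that $F=F_j$ satisfies $C_1C_22^j\leq\frac12F^{3/2}$. The first item gives $s(rx)\leq C_3s(x)$ for $1\leq r<F$. For $q=Fq'+r$ with $q'\geq1$ and $0\leq r<F$, we then have
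$$s(qx)\leq\tfrac12F^{3/2}s(q'x)+C_2C_3s(x),$$
and $s(qx)\leq2C_2C_3q^{3/2}s(x)$ follows by induction on $q$.

3. If $x\leq y\leq kx$, put $q=\lceil y/x\rceil$ and apply the second item to $y/q\in[\frac x2,x]$.
\end{proof}

\subsection{Separated sets and trees}

\begin{definition}
A \emph{$(t,h,M)$-set} is a subset of $S^t$ with at least $2^h$ elements, any two of which are at distance at least $2^{-M}$.
\end{definition}

For volume reasons, $M\gg h$ when $h$ is large. We aim at sets for which $t$, $h$ and $M$ are all comparable. Our starting point is the following consequence of the strong Tits alternative \cite[Corollary~1.9]{breuillard}, which applies because $\Gamma$ is linear and not virtually solvable.

\begin{theorem}[Breuillard]
There are $N_0$ and $\epsilon_1>0$, depending only on $G$, such that for every $\delta<\delta_0(S)$, some pair of elements of $S^{N_0}$ has all its nontrivial reduced words of length at most $(\log\frac1\delta)^{\epsilon_1}$ at distance $\gg\delta$ from $1$.
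\end{theorem}

Let $R(n)$ be the least real number such that, for some pair of elements of $S^{N_0}$, the $2^n$ positive words of length $n$ in this pair are $2^{-R(n)}$-separated. The function $R$ is non-decreasing, and there is always an $(N_0n,n,R(n))$-set. By minimality, two points of that set are at distance exactly $2^{-R(n)}$. Thus, for some $D=D(G)\geq20$ and all large $n$,
\begin{equation}\label{R}
n\ll R(n)\leq n^D\quad\mbox{and}\quad s(R(n))\leq2N_0n.
\end{equation}

To manipulate a separated set, we first give it the structure of a tree. In a binary tree, each inner vertex has a left and a right child. We write $a\wedge a'$ for the vertex where the paths from the root to the leaves $a$ and $a'$ part. Any set of leaves carries an induced binary tree, whose inner vertices are the $a\wedge a'$.

\begin{lemma}\label{tree}
There are constants $c_1,\eta_1\in(0,1)$, $C_1\geq1$ and an integer $Q$ with $2^Q\geq4C_1^2$, depending only on $G$, such that the following holds.\\
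Every finite $A\subset G$ of large enough cardinality has a subset $A'$, with $|A'|\geq|A|^{c_1}$, which is the set of leaves of a binary tree whose inner vertices $v$ have integer \emph{levels} $l(v)\geq0$, in such a way that:
\begin{enumerate}
\item The levels are all congruent modulo $Q$, and increase strictly along each path from the root.
\item For distinct $a,a'\in A'$, one has $d(a,a')\simeq2^{-l(a\wedge a')}$.
\item There is a unit vector $X_0$ such that, if $P=\exp(2^{-x}X)$ with $x\geq0$ and $|X-X_0|\leq\eta_1$, then for distinct $a,a'\in A'$,
$$C_1^{-1}2^{-x-l(a\wedge a')}\leq d(aPa^{-1},a'Pa'^{-1})\leq C_12^{-x-l(a\wedge a')}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
We use twice a standard Ramsey-type fact. If the inner vertices of a binary tree with $n$ leaves are colored with $q$ colors, then some set of at least $n^{1/q}$ leaves induces a monochromatic tree. Indeed, let $n_i$ be the largest cardinality of such a set for the color $i$, and let $n_i'$, $n_i''$ be the same numbers for the two subtrees of the root. Then $n_i\geq\max(n_i',n_i'')$, and $n_i=n_i'+n_i''$ for the color of the root. So $\prod n_i\geq\prod n_i'+\prod n_i''$, and $\prod n_i\geq n$ by induction.

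Losing a constant factor in cardinality, assume that $A$ has diameter at most $1$. By \cite[Theorem~1.1]{mn}, any metric space with $n$ points has a subset with at least $\sqrt n$ points that is equivalent to an ultrametric space, with distortion at most $256$. Rounding, we get on a subset of $A$ an ultrametric $\rho$, whose nonzero values are powers of $2$, with $\rho\leq d\leq512\rho$. Its balls form a tree, and we give the level $l$ to a ball of $\rho$-diameter $2^{-l}$. By volume, each vertex has $O(1)$ children. Replace a vertex with $p$ children by a chain of $p-1$ binary vertices of the same level, numbered from $1$ to $p-1$. Color each vertex by its number and by its level modulo $Q$, and pass to a monochromatic tree. This gives the first two items.

Fix an orthonormal basis $(X_i)$ of $\g$. For each inner vertex $v$, choose leaves $a,a'$ with $a\wedge a'=v$, and an index $i$ such that
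\begin{equation}\label{direction}
|(\Ad a)X_i-(\Ad a')X_i|\gg2^{-l(v)}.
\end{equation}
The set of leaves below either child of $v$ has diameter at most $512\cdot2^{-l(v)-Q}$. So if $Q$ is large enough, (\ref{direction}) holds for all pairs with $a\wedge a'=v$, with a constant independent of $Q$. Color $v$ by $i$ and pass again to a monochromatic tree, with corresponding vector $X_0$. Since $|(\Ad a)Y-(\Ad a')Y|\ll d(a,a')|Y|$ for all $Y$, the inequality (\ref{direction}) persists for $X$ near $X_0$, and its reverse also holds. This proves the third item with $C_1$ independent of $Q$, so that we can require $2^Q\geq4C_1^2$.
\end{proof}

Given such a tree and a large $x$, Lemma~\ref{steer} provides an element $P_x\in\Gamma$ of the form required in the third item, with $\ell(P_x)\ll s(x)$. The map $a\mapsto aP_xa^{-1}$ shifts all levels by $x$. We will multiply shifted copies, using the bi-invariance of the distance in the form
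\begin{equation}\label{dominant}
\Big|d(g_1\cdots g_k,\,g_1'\cdots g_k')-d(g_i,g_i')\Big|\leq\sum_{j\neq i}d(g_j,g_j').
\end{equation}

\subsection{Enlarging a separated set}

Each of the three constructions below multiplies $t$ and $h$ by comparable factors. The first one interleaves randomly shifted copies of a sparse set, in essentially the same range of scales.

\begin{proposition}[Interleaving]\label{interleave}
Suppose that there is a $(t,h,M)$-set, with $h$ large. Let $k\geq k_0(G)$ be an integer such that $M\leq2^{\sqrt k}h$, and assume that at least $k^{12}h$ integers $x\in[0,M]$ satisfy $s(x)\leq t$. Then there is a $(Ckt,\,ckh,\,3M)$-set.
\end{proposition}
\begin{proof}
By Lemma~\ref{tree}, we may work with a tree having exactly $2^H$ leaves, where $H=\lfloor c_1h\rfloor$. Its levels are at most $M+O(1)$. Among the given integers, choose a set $\mathcal{X}$ of large ones, all congruent modulo $Q$, with $|\mathcal{X}|\geq8k^{10}H$.

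Call an inner vertex \emph{balanced} if each child carries at least a proportion $k^{-4}$ of the leaves below it. An \emph{event} of a leaf $a$ is a vertex on the path to $a$ that is either balanced, or unbalanced and such that the path goes to the smaller child. In the second case, the event is \emph{rare}. Along the path, the number of leaves below the current vertex goes from $2^H$ to $1$. It is multiplied by at most $1-k^{-4}$ at a balanced vertex, and by at most $k^{-4}$ at a rare event. So each leaf has at most $H/(4\log_2k)$ rare events, and at most $2k^4H$ events in all.

Let $x_1,\dots,x_k\in\mathcal{X}$ and let $\bar a=(a_1,\dots,a_k)$ be a tuple of leaves. An event of $\bar a$ is a pair $(j,v)$ with $v$ an event of $a_j$. Its \emph{position} is $x_j+l(v)$. It is \emph{shared} if another event of $\bar a$ has the same position; that other event necessarily has a different index $j$. If the $x_j$ are independent and uniform in $\mathcal{X}$, the expected number of shared events of $\bar a$ is at most
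$$k^2(2k^4H)^2/|\mathcal{X}|\leq H/2.$$
We can therefore fix the $x_j$ so that at least half of the tuples have at most $H$ shared events.

The \emph{record} of a tuple is the set of triples $(j,l(v),e)$, where $(j,v)$ is a shared event and $e\in\{\mbox{left},\mbox{right}\}$ is the direction taken at $v$ by the path to $a_j$. There are at most $6kM$ possible triples. The number of records with at most $H$ elements is thus bounded by $(CkM/H)^H\leq2^{kH/4}$. So some $2^{3kH/4-1}$ tuples have the same record.

Next, choose uniformly at random a map $\chi$ from the set of possible positions to $\{1,\dots,k\}$. Say that $\bar a$ is \emph{compatible} with $\chi$ if $\chi(x_j+l(v))=j$ for each of its unshared rare events $(j,v)$. These events have distinct positions, so the probability of compatibility is at least $k^{-kH/(4\log_2k)}=2^{-kH/4}$. Hence, for some $\chi$, there is a family $\mathcal{F}$ of at least $2^{kH/2-1}$ compatible tuples with the same record.

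Let $\bar a\neq\bar a'$ be in $\mathcal{F}$. For each $j$ with $a_j\neq a_j'$, put $v_j=a_j\wedge a_j'$ and $\pi_j=x_j+l(v_j)$. We claim that the $\pi_j$ are distinct. The pair $(j,v_j)$ is an event of at least one of the two tuples, and of both if $v_j$ is balanced. It is a shared event of neither. Indeed, the records agree, while $v_j$ is the only vertex of its level on the paths to $a_j$ and $a_j'$, and these paths take opposite directions there. Now suppose that $\pi_i=\pi_j$ with $i\neq j$. If $v_j$ is balanced, then $(i,v_i)$ and $(j,v_j)$ are events of a common tuple, hence shared, which is excluded. The same goes for $v_i$. So each of $(i,v_i)$ and $(j,v_j)$ is an unshared rare event of one of the tuples, and compatibility gives $i=\chi(\pi_i)=\chi(\pi_j)=j$. This proves the claim.

Consider the products $\prod_ja_jP_{x_j}a_j^{-1}$, for $\bar a\in\mathcal{F}$. They have length $O(kt)$. With $\bar a$ and $\bar a'$ as above, let $\pi=\min\pi_j\leq2M+O(1)$. The $\pi_j$ being distinct and congruent modulo $Q$, Lemma~\ref{tree} and (\ref{dominant}) show that the two products are at distance at least
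$$C_1^{-1}2^{-\pi}-C_12^{-\pi}\sum_{i\geq1}2^{-iQ}\geq\frac{2^{-\pi}}{2C_1}\geq2^{-3M}.\qedhere$$
\end{proof}

The second construction puts copies of a set in disjoint ranges of scales. It preserves the following upper bound on local branching.

\begin{definition}
A set is \emph{$(w,u)$-thin} if, for every $\rho>0$, each of its subsets of diameter at most $\rho$ is a union of at most $2^u$ sets of diameter at most $2^{-w}\rho$.
\end{definition}

\begin{lemma}[Stacking]\label{stack}
Suppose that there is a $(w,u)$-thin $(t,h,M)$-set, with $h$ large and $w\leq M$. If $k\geq1$ is an integer with $\sigma(3kM)\leq t$, then there is a $(w,u+C)$-thin $(Ckt,\,c_1kh,\,5kM)$-set, contained in $B(1,2^{-2M})$.
\end{lemma}
\begin{proof}
Take $A'$ from Lemma~\ref{tree} and, for $\bar a=(a_1,\dots,a_k)$ with entries in $A'$, let
$$\Psi(\bar a)=\prod_{i=1}^ka_iP_{3iM}a_i^{-1}.$$
The factors after the $i$-th have total norm $O(2^{-3(i+1)M})$. So if $\bar a$ and $\bar a'$ first differ at the index $i$, then by (\ref{dominant}),
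$$d(\Psi(\bar a),\Psi(\bar a'))\simeq2^{-3iM}d(a_i,a_i')\geq2^{-3iM-M}.$$
This proves everything except thinness.

Take a family of at least two tuples whose image has diameter at most $\rho$, and let $i$ be the first index at which they do not all agree. Then $\rho\gg2^{-3iM-M}$, and the $i$-th entries form a set of diameter $O(2^{3iM}\rho)$. Given a small constant $c$, the thinness of $A'$ and a volume argument split this set into $O_c(2^u)$ pieces of diameter at most $c2^{3iM-w}\rho$. Tuples whose $i$-th entries are in the same piece have images at distance $O(c2^{-w}\rho+2^{-3(i+1)M})$. This is at most $2^{-w}\rho$, because $2^{-w}\rho\gg2^{-3iM-2M}$.
\end{proof}

The third construction multiplies randomly conjugated copies of a thin set. The argument is a variant of Kaufman's proof of Marstrand's projection theorem \cite{kaufman}. Thanks to thinness, the conjugating elements are only needed to precision $2^{-w}$, which can be much coarser than $2^{-M}$.

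\begin{lemma}[Superposition]\label{superpose}
Let $A\subset B(1,2^{-w})$ be a $(w,u)$-thin $(t,h,M)$-set, with $w$ large, $u\geq1$ and $M\leq2^{w/8}$. For every integer $J$ with $1\leq J\leq\frac w{4u}$, there is a $\big(J(t+2T(w)),\,Jh-1,\,M+w\big)$-set.
\end{lemma}
\begin{proof}
For a unit vector $Y$, any $V\in\g$ and $r>0$, the Haar measure of the set $\{g\,|\,|(\Ad g)Y-V|\leq r\}$ is $O(r)$. Indeed, the orbit of $Y$ is connected and has diameter $\gg1$. It therefore contains $\gg1/r$ disjoint balls of radius $2r$, and they all have the same invariant measure.

Let $g_1,\dots,g_J$ be independent and Haar distributed. Fix $\bar a\in A^{\times J}$, and write $Y_j=\log a_j$. Sort the other tuples $\bar a'$ according to the power $\rho$ of $2$ such that $\frac\rho2<\max_j|Y_j-Y_j'|\leq\rho$; there are $O(M)$ values of $\rho$. By thinness, the tuples with a given $\rho$ fall into at most $2^{uJ}\leq2^{w/4}$ classes, within which each $Y_j'$ varies by $O(2^{-w}\rho)$. Pick a representative $\bar a''$ in each class. Call $\bar a$ \emph{isolated} if
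$$\Big|\sum_j(\Ad g_j)(Y_j-Y_j'')\Big|\geq2^{-w/2}\rho$$
for all $\rho$ and all representatives. Each inequality fails with probability $O(2^{-w/2})$, as one sees by conditioning on all the $g_j$ but one. So $\bar a$ is isolated with probability $1-O(M2^{-w/4})\geq\frac12$. Fix the $g_j$ so that at least half of the tuples are isolated.

Choose $\gamma_j\in S^{T(w)}$ within $2^{-w}$ of $g_j$, and let $\Psi(\bar a)=\prod_j\gamma_ja_j\gamma_j^{-1}$. On the ball of radius $O(J2^{-w})$, the differential of $V\mapsto\log(e^Ue^Ve^W)$ is the identity up to $O(J2^{-w})$. Changing one factor at a time, we find that for $\bar a'$ in the class of $\bar a''$,
$$\log\Psi(\bar a)-\log\Psi(\bar a')=\sum_j(\Ad g_j)(Y_j-Y_j'')+O(J^22^{-w}\rho).$$
As $J\leq w$, the images of the isolated tuples are at mutual distance $\gg2^{-w/2-M}$.
\end{proof}

\section{Proof of the diameter theorem}\label{proof}

\subsection{From a sparse set to a net}

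We use the Product Theorem in the following form \cite[Theorem~3.9]{saxce}.

\begin{theorem}[de Saxc\'e]\label{product}
There is an open ball $U$ around $1$ in $G$ with the following property. For $\theta\in(0,d)$ and $\kappa>0$, there is $\epsilon_0>0$ such that, if $\delta$ is small enough and $A\subset U$ satisfies
\begin{enumerate}
\item $N(A,\delta)\leq\delta^{-\theta-\epsilon_0}$,
\item $N(A,\rho)\geq\delta^{\epsilon_0}\rho^{-\kappa}$ for all $\rho\geq\delta$,
\item for every proper closed connected subgroup $H$, some point of $A$ is at distance at least $\delta^{\epsilon_0}$ from $H$,
\end{enumerate}
then $N(AAA,\delta)>\delta^{-\epsilon_0}N(A,\delta)$.
\end{theorem}

\begin{lemma}\label{net}
Given $\kappa>0$, there is $\epsilon\in(0,1)$, depending only on $G$ and $\kappa$, such that the following holds for $m$ large. If there is a $(t,\kappa x,x)$-set for every $x\in[\epsilon m,m]$, then
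$$T(m)\leq T(m/2)+O(t).$$
\end{lemma}
\begin{proof}
Take $\epsilon_0$ from Theorem~\ref{product} with $\theta=d-\frac1{10}$. Let $\epsilon=\min(\frac12,\frac{\epsilon_0}\kappa)$, $\delta=2^{-m-2}$ and $V_n=S^n\cap U$. Covering $G$ by $O(1)$ small balls and translating, we see that $N(V_{2n},\rho)\gg N(S^n,\rho)$ for all $\rho$. So for $n\geq2t$, the set $V_n$ satisfies the second hypothesis of Theorem~\ref{product}, which is trivial for $\rho\geq2^{-\epsilon m}$.

It also satisfies the third. Indeed, by irreducibility and compactness, every proper nonzero subspace of $\g$ is moved a distance $\gg1$ by some element of $\Ad U$. Applying this to the Lie algebra of $H$, we find a point of $U$ at distance $\gg1$ from $H$. That point is close to $V_n$, because $t\geq\kappa m/\log_2|S|$ is large.

Thus $N(V_{6n},\delta)\gg\delta^{-\epsilon_0}N(V_n,\delta)$ as long as $N(V_n,\delta)\leq\delta^{-\theta}$. After $O(1)$ steps, we reach an integer $n\ll t$ with $N(S^n,\delta)\geq\delta^{-d+1/10}$.

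We finish with the quasirandomness argument of Gowers \cite{gowers}, carried over to compact Lie groups in \cite{trou}. Let $f$ be the indicator function of the $\delta$-neighborhood of $S^n$, normalized to have integral $1$, so that $\|f\|_2^2\ll\delta^{-1/10}$. The continuous function $\varphi=f*f*f*f$ is supported in the $4\delta$-neighborhood of $S^{4n}$. Let $\pi_\lambda$ be the irreducible representation with highest weight $\lambda$. Its dimension satisfies $d_\lambda\gg|\lambda|$, and $\|\pi_\lambda(g)-1\|\ll|\lambda|\,\|g\|$. As $f$ is symmetric, $\pi_\lambda(\varphi)$ is a non-negative operator, and by Parseval's formula,
$$\tr\pi_\lambda(\varphi)\leq\|\pi_\lambda(f)\|_{HS}^4\leq d_\lambda^{-1}\|f\|_2^2\,\|\pi_\lambda(f)\|_{HS}^2.$$
Splitting the Fourier series of $\varphi$ at $|\lambda|=L$ gives
$$|\varphi(g)-\varphi(1)|\leq\sum_\lambda d_\lambda\tr\pi_\lambda(\varphi)\,\|\pi_\lambda(g)-1\|\ll L\|g\|\varphi(1)+L^{-1}\|f\|_2^4.$$
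Moreover $\varphi(1)\geq1$. Taking for $L$ a suitable multiple of $\delta^{-1/5}$, we see that $\varphi>0$ on a ball of radius $\gg\delta^{1/5}$ around $1$. So every $g$ with $\|g\|\leq2^{-m/2}$ is within $2^{-m}$ of $S^{4n}$, and $T(m)\leq T(m/2)+4n$.
\end{proof}

The next proposition is the central estimate. It says that a separated set, however sparse, can be turned into a net at the cost of a constant factor, provided that small elements are cheap enough.

\begin{proposition}\label{engine}
Given $B\geq1$, there is $C=C(G,B)$ such that the following holds for every large integer $n$ and all $\Lambda\geq C$ and $\omega\geq1$. Suppose that
$$\max(R(n),\Lambda n)\leq M\leq m\leq\Lambda^Bn,$$
and that
\begin{enumerate}
\item[(a)] for each $u\in[n,M/\Lambda]$, at least $\Lambda u$ integers $x\in[0,M]$ satisfy $s(x)\leq\omega u$,
\item[(b)] $\sigma(x)\leq\omega x/\Lambda^2$ for all $x\in[M,m]$.
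\end{enumerate}
Then
$$T(m)\leq C\omega m+\Lambda^2T(\Lambda M).$$
\end{proposition}
\begin{proof}
We apply in turn the three constructions of Section~\ref{tools}, each $O_B(1)$ times.

\emph{Interleaving.} Let $k=\lfloor\Lambda^{1/12}\rfloor$. Start from a $(t_0,h_0,M)$-set with $t_0=N_0\omega n$ and $h_0=n$. Suppose that we have a $(t_i,h_i,3^iM)$-set with $t_i\geq\omega h_i$ and $n\leq h_i\leq M/\Lambda$. By (a), Proposition~\ref{interleave} applies, as long as $3^i\Lambda^B\leq2^{\sqrt k}$. It gives a $(t_{i+1},h_{i+1},3^{i+1}M)$-set with $t_{i+1}=Ckt_i$ and $h_{i+1}=ckh_i$, where $C\geq1\geq c$. Since $ck\geq\Lambda^{1/24}$, we have $h_i>M/\Lambda$ after at most $24B+1$ steps, and we stop there. We have obtained a $(t,h,w)$-set with
$$t\simeq\omega h,\qquad M\leq w\ll M,\qquad \Lambda^{11/12}\leq\frac wh\ll\Lambda.$$
After discarding points, it has at most $2^{h+1}$ elements, and so it is $(w,h+1)$-thin. We may assume that $w\leq\Lambda M\leq m$, since the conclusion is trivial if $m\leq\Lambda M$.

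\emph{Stacking.} Let $x\in[w,m]$. Put $L=\lceil3B\rceil$ and let now $k=\lceil(x/w)^{1/L}\rceil$, so that $k\leq2\Lambda^{1/3}$ and $k^Lw\simeq x$. We apply Lemma~\ref{stack} $L$ times. After $i$ steps we have a $(w,h+O(1))$-thin $(t_i',h_i',M_i)$-set, with
$$t_i'\simeq\omega k^ih,\qquad h_i'\simeq k^ih,\qquad M_i=(5k)^iw.$$
For $i<L$, we have $M\leq3kM_i\ll m$. By (b) and Lemma~\ref{arith},
$$\sigma(3kM_i)\ll\frac{\omega kM_i}{\Lambda^2}\ll\frac k\Lambda\,t_i',$$
so the hypothesis $\sigma(3kM_i)\leq t_i'$ holds at each step. The final set lies in $B(1,2^{-w})$.

\emph{Superposition.} We have $M_L\ll\Lambda^Bn\leq w^B$, so $M_L\leq2^{w/8}$. Apply Lemma~\ref{superpose} with $u=2h$ and $J=\lfloor\frac w{8h}\rfloor\ll\Lambda$. As $Jk^Lh\simeq x$, this gives a $(t',h',M')$-set with
$$t'\ll\omega x+\Lambda T(\Lambda M),\qquad h'\gg x,\qquad M'\ll x.$$

Rescaling $x$, we get constants $\kappa$ and $C'$ such that for every $x\in[C'M,m]$, there is a $\big(C'(\omega x+\Lambda T(\Lambda M)),\kappa x,x\big)$-set. Let $\epsilon$ be given by Lemma~\ref{net}, and assume $\Lambda\geq C'/\epsilon$. For every $m'\in[\Lambda M,m]$, we then have
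$$T(m')\leq T(m'/2)+O\big(\omega m'+\Lambda T(\Lambda M)\big).$$
Summing over the at most $B\log_2\Lambda$ values $m'=m,\frac m2,\dots$ that exceed $\Lambda M$ proves the proposition.
\end{proof}

\subsection{An extremal scale}

We now show that every scale is near a range of scales at which the diameter is logarithmic. On a logarithmic axis, the distance to that range is at most a constant times its length.

\begin{proposition}\label{range}
There is $C=C(G)$ such that, for every large integer $N$, one can find $K\in[2,N^C]$ and $m_1\geq1$ with
$$K^{-C}N\leq m_1\leq K^CN$$
and $T(m)\leq Cm$ for all $m\in[m_1,K^{1/10}m_1]$.
\end{proposition}

The proof occupies this subsection and the next one. For $y$ large, let $\nu(y)$ be the largest $n$ such that $R(n)\leq y$. By (\ref{R}), we have $\nu(y)\geq\lfloor y^{1/D}\rfloor$. The function
$$\Phi(y)=\max\Big\{1,\ \frac y{\nu(y)},\ \Big(\frac{\sigma(y)}y\Big)^{1/0.55},\ \Big(\frac{T(y)}y\Big)^{1/0.65}\Big\}$$
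measures how badly the scale $2^{-y}$ behaves. By (\ref{apriori}), there is $y_0=y_0(S)$ such that $\Phi(y)\leq2y^{1-1/D}\leq y$ for $y\geq y_0$.

Let $\beta=1-\frac1{2D}$ and
$$\psi(y)=\min\big\{(y/N)^{1/400},\,(N/y)^\beta\big\}.$$
Since $\Phi\psi$ tends to $0$ at infinity, we can choose an integer $y\geq y_0$ that maximizes it among such integers. We fix this $y$ and put $K=\Phi(y)$. From $K\psi(y)\geq\Phi(N)\geq1$ and $K\leq2y^{1-1/D}$, we get
\begin{equation}\label{location}
K^{-400}\leq\frac yN\leq K^2\quad\mbox{and}\quad N^{1/800}\leq y\leq(2N)^{2D}.
\end{equation}
In particular $y$ is large, and $K\leq y\leq N^{O(1)}$. By maximality, for integers $y'$,
\begin{align}
\Phi(y')&\leq K(y/y')^{1/400}&&\mbox{if }y_0\leq y'\leq y,\label{below}\\
\Phi(y')&\leq K(y'/y)^\beta&&\mbox{if }y'\geq y.\label{above}
\end{align}

Let $K_0$ be a sufficiently big constant depending only on $G$. If $K\leq K_0$, then $\Phi(N)\leq K_0$, so $T(m)\leq2K_0m$ for $m\in[\frac N2,N]$. The proposition then holds, with $2^{10}$ in place of $K$. From now on, we assume $K>K_0$, and we put
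$$\Lambda=K^{0.01}.$$
Applying (\ref{below}) to the integers nearest to $x$, we find that for every real $x\in[y/K^2,y]$ with $x\geq y_0+1$,
\begin{equation}\label{coarse}
\nu(x)\gg\frac{x}{\Lambda^{1/2}K},\qquad\sigma(x)\ll\Lambda^{1/2}K^{0.55}x,\qquad T(x)\ll\Lambda^{1/2}K^{0.65}x.
\end{equation}
This applies in particular to every $x\in[y/\Lambda^4,y]$, as $y/\Lambda^4\geq y^{0.96}$.

We first record what Proposition~\ref{engine} gives when small elements are not especially cheap. Let $B_1=12D+3$ and $B=100(B_1+2)$.

\begin{lemma}\label{slow}
Let $m\in[y,K^{B_1}y]$ and $\mu\geq K^{0.55}$. If $\sigma(x)\leq\mu x$ for all $x\in[y,m]$, then
$$T(m)\ll\Lambda^3\mu m+K^{0.645}y.$$
\end{lemma}
\begin{proof}
Put $M=y/\Lambda^4$ and $n=\min(\nu(M),\lfloor M/\Lambda\rfloor)$. Then $n$ is large, and $\max(R(n),\Lambda n)\leq M$. By (\ref{coarse}), we have $n\geq y/K^2$, so that $m\leq\Lambda^Bn$. Using (\ref{coarse}) again, $\sigma(x)\leq\Lambda\mu x$ for all $x\in[n,m]$. Thus (a) and (b) hold with $\omega=\Lambda^3\mu$; for (a), take all the integers of $[0,\Lambda u]$. Proposition~\ref{engine} gives
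$$T(m)\ll\Lambda^3\mu m+\Lambda^2T(y/\Lambda^3),$$
and the last term is $O(\Lambda^{-1/2}K^{0.65}y)$ by (\ref{coarse}).
\end{proof}

We can now identify the reason why $\Phi(y)$ is big: there is an abnormally short word at depth $y$.

\begin{lemma}\label{cheap}
We have $\sigma(y)<K^{0.55}y$ and $s(y)\ll y/K$.
\end{lemma}
\begin{proof}
Let $n=\nu(y/\Lambda)$. Then $R(n)\leq y/\Lambda$, and $n\gg y/(\Lambda^{3/2}K)$ by (\ref{coarse}). Any $x\in[0,y]$ can be written $x=qR(n)+r$, with $0\leq r<R(n)$ and $q$ an integer such that $q\ll y/n$. By Lemma~\ref{arith}, (\ref{R}) and (\ref{coarse}),
$$s(x)\ll(y/n)^{3/2}n+\sigma(y/\Lambda)\ll\Lambda^{3/4}K^{1/2}y+\Lambda^{-1/2}K^{0.55}y.$$
As $K>K_0$, this gives $\sigma(y)<K^{0.55}y$.

Lemma~\ref{slow}, with $m=y$ and $\mu=K^{0.55}$, now shows that $T(y)\ll K^{0.645}y$, so that $T(y)<K^{0.65}y$. The maximum defining $\Phi(y)$ is therefore attained by its second term: $K=y/\nu(y)$.

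Let $n'=\nu(y)+1$, so that $R(n')>y$. If we had $R(n')>y+1$, then $\nu(y+1)$ would equal $\nu(y)$, giving $\Phi(y+1)\geq K\frac{y+1}y$, in contradiction with (\ref{above}). So $y<R(n')\leq y+1$. By Lemma~\ref{steer} and (\ref{R}), we conclude that $s(y)\ll n'\ll y/K$.
\end{proof}

\subsection{From a very small element to a range of good scales}

\begin{proof}[End of the proof of Proposition~\ref{range}]
Let
$$h=\lceil K^{0.55}y\rceil\quad\mbox{and}\quad Z=\lceil Ky\rceil,\quad\mbox{so that}\quad Z/h\simeq K^{0.45}.$$
Writing any $x\in[0,Z]$ as $qy+r$ with $0\leq r<y$, we deduce from Lemmas~\ref{arith} and~\ref{cheap} that
\begin{equation}\label{sigmaZ}
\sigma(Z)\ll K^{3/2}\frac yK+\sigma(y)\ll h.
\end{equation}
Thus words of length $O(h)$ reach every depth up to $Z$, which is much larger than $h$. We will apply Proposition~\ref{engine} with $n=h$ and $\omega=O(1)$. The difficulty is that $R(h)$ may be much larger than $Z$. But in that case, $R(h)$ is itself the depth of a short word, and we use both families of depths together.

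First we bound $R(h)$. If $y'$ is an integer with $y\leq y'<R(h)$, then $\nu(y')<h$, and (\ref{above}) gives $y'/h\leq K(y'/y)^\beta$. Hence $(y'/y)^{1/(2D)}\leq Kh/y\leq K^2$. It follows that $R(h)\leq K^{4D}y+1$. Define
$$W=\max(Z,\lceil R(h)\rceil),\qquad p=\lceil W/Z\rceil,\qquad M=pW,$$
and
$$m_1=pK^{0.7}M,\qquad m_2=pK^{0.8}M.$$
Then $\frac12pZ\leq W\leq pZ$ and $p\leq K^{4D}$, and
\begin{equation}\label{sizes}
\max(y,R(h),\Lambda h)\leq M\leq\Lambda M\leq m_1\leq m_2\leq K^{B_1}y\leq\Lambda^Bh.
\end{equation}
We have $s(W)\ll h$, by (\ref{sigmaZ}) if $W=Z$, and by (\ref{R}) and Lemma~\ref{steer} otherwise. So Lemma~\ref{arith} and (\ref{sigmaZ}) give, for every integer $k\geq1$,
\begin{equation}\label{grid}
s(qW+r)\ll k^{3/2}h\quad\mbox{for }q\in\{0,\dots,k\}\mbox{ and }0\leq r\leq\min(kZ,W).
\end{equation}

\emph{Condition (a).} Let $u\in[h,M/\Lambda]$ and $k=\min(p,\lfloor(u/h)^{2/3}\rfloor)$. The integers $qW+r$ with $0\leq q<k$ and $0\leq r<\min(kZ,W)$ are distinct and lie in $[0,M]$. By (\ref{grid}), they satisfy $s(qW+r)\ll u$. If $k=p$, there are $M\geq\Lambda u$ of them. If $k<p$, then $kZ<W$ and $k^{3/2}\gg u/h$, so their number is
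$$k^2Z\gg u\,Z/h\gg K^{0.45}u,$$
which again exceeds $\Lambda u$. So (a) holds with $n=h$ and $\omega=O(1)$.

\emph{Condition (b).} Taking $k=p$ in (\ref{grid}) gives $\sigma(M)\ll p^{3/2}h$. Since $M\geq\frac12p^2Z$, Lemma~\ref{arith} yields, for $x\in[M,m_2]$,
\begin{equation}\label{fine}
\frac{\sigma(x)}x\ll\Big(\frac xM\Big)^{1/2}\frac{p^{3/2}h}M\ll\Big(\frac x{pM}\Big)^{1/2}\frac hZ\ll K^{0.4-0.45}=\Lambda^{-5}.
\end{equation}
So (b) holds for every $m\in[M,m_2]$. By (\ref{sizes}) and Proposition~\ref{engine},
\begin{equation}\label{almost}
T(m)\ll m+\Lambda^2T(\Lambda M)\quad\mbox{for }m\in[m_1,m_2].
\end{equation}

\emph{The coarse scales.} It remains to bound $T(\Lambda M)$. We have
$$\sigma(x)\ll p^{1/2}K^{0.55}x\quad\mbox{for }x\in[y,\Lambda M].$$
Indeed, on $[y,Z]$ this follows from $\sigma(x)\ll h$. On $[Z,W]$, it follows from $\sigma(x)\ll(x/Z)^{3/2}h\ll p^{1/2}x$. On $[W,M]$, it follows from $\sigma(x)\ll p^{3/2}h\ll p^{1/2}W$. On $[M,\Lambda M]$, it follows from (\ref{fine}). Lemma~\ref{slow} therefore gives
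$$\Lambda^2T(\Lambda M)\ll\Lambda^6p^{1/2}K^{0.55}M+\Lambda^2K^{0.645}y\ll p^{1/2}K^{0.61}M\leq m_1.$$
With (\ref{almost}), this shows that $T(m)\ll m$ on $[m_1,m_2]=[m_1,K^{1/10}m_1]$. The required bounds on $K$ and $m_1$ follow from (\ref{location}) and (\ref{sizes}).
\end{proof}

The theorem now follows from a covering argument.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $C$ be the constant of Proposition~\ref{range}, and let
$$E=\{\log m\,|\,m\geq1,\ T(m)\leq Cm\}\subset[0,\infty).$$
Apply the proposition to $N=\lceil e^\tau\rceil$. For every real $\tau\geq\tau_0(S)$, we get an interval $I_\tau\subset E$, whose length $r_\tau=\frac1{10}\log K$ satisfies $1\ll r_\tau\ll\tau$, and which is contained in
$$I_\tau^*=(\tau-C'r_\tau,\tau+C'r_\tau),$$
where $C'$ depends only on $G$. For $\Theta>\tau_0$, finitely many of the $I_\tau^*$, with $\tau\in[\tau_0,\Theta]$, cover $[\tau_0,\Theta]$. By Vitali's covering lemma, some disjoint subfamily has total length at least $\frac13(\Theta-\tau_0)$. The corresponding intervals $I_\tau$ are disjoint, have total length $\gg\Theta-\tau_0$, and lie in $E\cap[0,C''\Theta]$, where $C''$ depends only on $G$. So the lower density of $E$ is bounded below by a positive constant depending only on $G$.
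\end{proof}

\begin{remark}
If $R(n)=O_S(n)$, then Lemma~\ref{net} alone gives $T(m)=O_S(m)$ at every scale. The scales that escape our argument come from places where $R(n)/n$ jumps from a bounded value to a big one $K$. There, we have no way of producing words of length $O(x)$ at the depths $x$ between $n$ and $Kn$. We do not know whether the diameter can really fail to be logarithmic at such scales; the spectral gap conjecture implies that it cannot.
\end{remark}

\end{document}
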